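\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{mainagain}{Theorem \ref{thm:main}}
\renewcommand\paragraph[1]{\par\smallskip\noindent{\bfseries #1~}}
\newcommand{\e}{\varepsilon}
\newcommand{\lcp}{\operatorname{lcp}}
\newcommand{\hole}{\square}

\title{\bfseries Regular word functions have a Myhill--Nerode\\ characterization without origins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to characterize the functions computed by deterministic two-way
transducers without mentioning any machine. A characterization in the style of
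Myhill and Nerode is known in the origin semantics, where every output letter is
linked to an input position. Here we prove one in the classical semantics. A
function $f$ is regular if and only if the pairs $(u,v)$ can be covered by
finitely many rectangles, on each of which $f(uv)$ is a concatenation of a fixed
number of words, each depending only on $u$ or only on $v$. We assume neither
computability nor any coherence between different cuts of the input. This proves
a conjecture of Boja\'nczyk, Lopez, Stefa\'nski and Yaghoubi on two-party
protocols. We also show that the same condition characterizes the MSO-definable
functions from binary trees to words.
\end{abstract}

\section{Introduction}

By the Myhill--Nerode theorem, a language is regular exactly when a bounded
amount of information has to cross any cut of the input. Machine-independent
descriptions are also known for the functions computed by one-way transducers,
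both deterministic~\cite{Cho77} and non-deterministic~\cite{RS91}. The situation
is different for the \emph{regular functions}, which are defined by deterministic
two-way transducers, or equivalently by transductions in monadic second-order
logic (MSO)~\cite{EH01}, or by copyless streaming transducers~\cite{AC10}. Such a
function may copy and reorder its input, and its graph does not say which part of
the input is responsible for which part of the output.

The \emph{origin semantics} of Boja\'nczyk~\cite{Boj14} avoids this obstacle by
making the missing information part of the function. With origins, regular
functions do have a Myhill--Nerode theorem~\cite{Boj14}, and Bose, Muscholl,
Penelle and Puppis~\cite{BMPP18} showed that equivalence is decidable even for
non-deterministic two-way transducers. One function can carry many different
origins, and the resynchronizers of~\cite{BMPP18} serve to compare them. In all
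these results the origins are given. We ask when a bare function admits regular
origins at all.

There is an evident necessary condition. Cut the input of a deterministic two-way
transducer into a prefix $u$ and a suffix $v$. Once one of the finitely many
crossing sequences at the cut is fixed, the output has the form
\[
  x_0(u)\,y_1(v)\,x_1(u)\cdots y_k(v)\,x_k(u).
\]
Call a function \emph{splittable} if it has this form after a finite case
distinction on $u$ and on $v$. Our main result is that every splittable function
is regular. The case distinctions and the maps $x_s,y_s$ are arbitrary, and the
factorizations at different cuts of the same input may be unrelated.
Splittability is the same as computability by the two-party protocols of
Boja\'nczyk, Lopez, Stefa\'nski and Yaghoubi~\cite{BLSY26}. The result therefore
proves their conjecture that these protocols compute exactly the regular
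functions.

The proof recovers enough origin information from the function itself. We fix a
suffix $v$, vary the prefix over a finite set, and look for factors of the output
that survive all the variations, up to a bounded shift. After removing a nearly
periodic margin from these factors we obtain \emph{cores}. Unlike the given
pieces $y_s(v)$, the cores at successive cuts are nested. Everything outside the
cores is nearly periodic, and can be produced by counting.

Our second result extends the characterization to functions from binary trees to
words, where a cut separates a subtree from its context. Here the splittable
functions are exactly the MSO-definable ones.

\paragraph{Related work and discussion.}
The closest work is~\cite{BLSY26}. It shows that regular functions are computed
by protocols, that protocols have linear growth and preserve regular languages
under preimage, and that the conjecture holds for a one-letter output alphabet.
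The last result relies on commutativity of the output. We need it as a base case
and include a short proof. The algebraic characterization of regular functions
in~\cite{BN23} is machine-independent too, but it implicitly carries origins, as
observed in~\cite{BLSY26}.

Two of our tools adapt classical ideas for one-way
transducers~\cite{Cho77,RS91}: comparing inputs by a bounded distance between
their outputs, and normalizing by longest common prefixes. Periodicity is known
to govern the freedom in choosing origins. It does so in one-way
definability~\cite{BGMP18}, and in the theorem of Filiot, Jecker, L\"oding and
Winter~\cite{FJLW23} that equivalent streaming transducers have bounded delay
modulo periodic factors. Those results pump loops of given transducers, whereas
we have no transducer to start from. Finally, Lemma~\ref{lem:test} is a version,
with several unknown words, of the small test sets for longest common prefixes of
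Luttenberger, Palenta and Seidl~\cite{LPS18}.

\paragraph{Overview.}
Section~\ref{sec:prelim} fixes the terminology. The characterization for words is
proved in Section~\ref{sec:words}, and the one for trees in
Section~\ref{sec:trees}.

\section{Preliminaries}\label{sec:prelim}

Alphabets are finite and functions are total. We write $z(i)$ for the $i$-th
letter of a word $z$, and $z[I]$ for its factor on an interval $I$ of positions.
The \emph{offset} of an occurrence of a factor is the number of letters before
it. The \emph{components} of a set of positions are its maximal intervals. Edit
distance counts insertions and deletions, and $\lcp$ denotes the longest common
prefix. The \emph{convolution} of finitely many words writes them on parallel
tracks, padded on the right with blanks.

\paragraph{Breaks and weights.}
Let $P\ge1$. A \emph{$P$-break} of $z$ is an interval $[i,i+P]$ of positions with
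$z(i)\ne z(i+P)$. The \emph{$P$-weight} of a word, or of an interval, is the
number of $P$-breaks contained in it. A word has \emph{period} $P$ if its
$P$-weight is $0$. It then has every multiple of $P$ as a period.

A product of $n$ words of period $P$ has $P$-weight at most $nP$. Conversely, a
word of $P$-weight $n$ is a product of at most $n+1$ words of period $P$, found
by repeatedly removing the longest prefix of period $P$. A function is
\emph{light} if its values have bounded $P$-weight for some $P$, and hence for
every multiple of $P$. We often use the \emph{overlap property}: a word that
occurs in another one at two offsets differing by $d>0$ has period $d$.

\paragraph{Transducers.}
A function $\Sigma^*\to\Gamma^*$ is \emph{regular} if a deterministic two-way
transducer computes it, and \emph{rational} if an unambiguous one-way transducer
does. Rational functions are regular. Extracting the factor on an MSO-definable
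interval is a rational function. A function is \emph{recognizable} if it has
finite range and the preimage of each value is a regular language. Regular
functions are closed under composition, reversal of the input, pointwise
concatenation, and recognizable case distinction (see~\cite{EH01}).

A \emph{streaming transducer} is a deterministic one-way automaton with finitely
many registers that hold words. Each transition updates the registers by
concatenations of letters and old register contents, with copying allowed. The
output is a concatenation of the same kind, chosen by the last state. A function
$f$ has \emph{linear growth} if $|f(w)|=O(|w|+1)$.

\begin{theorem}[\cite{AC10,FR17,DFG20}]\label{thm:sst}
A function is regular if and only if it has linear growth and is computed by a
streaming transducer.
\end{theorem}

\paragraph{Splittable functions.}
A \emph{rectangle} is a non-empty set $A\times B$ with $A,B\subseteq\Sigma^*$.

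\begin{definition}\label{def:split}
A \emph{factorization} of $f:\Sigma^*\to\Gamma^*$ on a rectangle $A\times B$
consists of maps $x_0,\dots,x_k:A\to\Gamma^*$ and $y_1,\dots,y_k:B\to\Gamma^*$,
called \emph{pieces}, such that
\begin{equation}\label{eq:fact}
  f(uv)=x_0(u)\,y_1(v)\,x_1(u)\cdots y_k(v)\,x_k(u)
  \qquad\text{for all }u\in A,\ v\in B.
\end{equation}
The function $f$ is \emph{splittable} if $\Sigma^*\times\Sigma^*$ is a finite
union of rectangles on each of which $f$ has a factorization.
\end{definition}

We may always \emph{subdivide} a rectangle according to a function of $u$, or of
$v$, that has finite range. In particular, we may assume that the rectangles form
a \emph{grid}, that is, the product of two finite partitions. The classes of
these partitions are called \emph{colours}. For tuples $x=(x_0,\dots,x_k)$ and
$y=(y_1,\dots,y_k)$ of words, we write $x\langle y\rangle$ for
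$x_0y_1x_1\cdots y_kx_k$.

\begin{example}
The function $w\mapsto ww$ has the factorization $u\cdot v\cdot u\cdot v$ on a
single rectangle. The function $w\mapsto0^{|w|}$ has the factorization
$0^{n(u)}\cdot0^{|v|}\cdot0^{|u|-n(u)}$ for any choice of $n(u)\le|u|$,
computable or not. So the set of output positions attributed to the prefix need
not grow when the cut moves to the right, as it would if it came from origins.
\end{example}

\paragraph{Protocols.}
In a protocol~\cite{BLSY26}, Alice holds $u$, Bob holds $v$, and they exchange a
fixed number of messages. A message is a bit, a fresh word over $\Gamma$, or the
concatenation of two earlier word messages. The sender's choice is an arbitrary
function of their own input and of the earlier bits. Received words cannot be
inspected. The protocol computes $f$ if its last message is $f(uv)$ for all
$u,v$.

A function is computed by a protocol if and only if it is splittable. Indeed, fix
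the kinds of the messages, the bits, and the concatenations performed. There are
finitely many choices, and the pairs $(u,v)$ that realize a given one form a
rectangle. On it, the result is a fixed concatenation of fresh words, each
depending on its sender's input only. Conversely, given a grid, the parties
exchange their colours, send their pieces, and concatenate them.

\section{Regularity of splittable functions}\label{sec:words}

This section proves the characterization for words.

\begin{theorem}\label{thm:main}
A function $f:\Sigma^*\to\Gamma^*$ is regular if and only if it is splittable, or
equivalently, computed by a protocol.
\end{theorem}

We first treat light functions. The general case then takes three steps: we align
the outputs for different prefixes, extract cores from the aligned outputs, and
compute the cores by a recursion on the input. The following closure properties
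are used throughout.

\begin{lemma}\label{lem:closure}
Let $f$ be splittable.
\begin{enumerate}
\item For every word $u$, the function $v\mapsto f(uv)$ is splittable.
\item For every rational function $r$, the function $r\circ f$ is splittable.
\item If $f$ has finite range, then it is recognizable.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, replace each rectangle $A\times B$ by
$\{m:um\in A\}\times B$.

For the second, take a transducer for $r$. Subdivide the rectangles so as to fix,
for each piece, the set of pairs of states connected by a run on that piece. One
sequence of states at the borders of the pieces then gives a successful run on
the whole rectangle. Replace each piece by the output of a run between the chosen
states.

For the third, note that every piece is a factor of a value of $f$. After
subdividing we get a grid with $f(uv)$ constant on each rectangle, and the
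Myhill--Nerode theorem applies.
\end{proof}

\subsection{Regularity of light functions}\label{sec:light}

\begin{proposition}[\cite{BLSY26}]\label{prop:unary}
Every splittable function with a one-letter output alphabet is regular.
\end{proposition}

\begin{proof}
Let $\ell(w)$ be the length of the output. On each rectangle of a grid,
$\ell(uv)$ is the sum of a function of $u$ and a function of $v$. Declare $u,u'$
equivalent if $\ell(uv)-\ell(u'v)$ is bounded as $v$ varies. This is a right
congruence. It has finite index, since words of the same colour are equivalent.
Choose a representative $u_A$ of each class $A$, with $\e$ representing its own
class, and let $\ell_A(v)=\ell(u_Av)$. For a letter $a$, write $A\cdot a$ for the
class of $u_Aa$.

The \emph{defect} $\ell_A(av)-\ell_{A\cdot a}(v)$ is bounded, so it is determined
by its residue modulo a large number. By Lemma~\ref{lem:closure}, this residue is
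a recognizable function of $v$. Hence there is a deterministic automaton, reading
from right to left, whose state $q(v)$ determines all defects. Put
\[
  \ell'_A(v)=\ell_A(v)-\min\{\ell_A(v'):q(v')=q(v)\}\ \ge\ 0.
\]
The difference $\ell'_A(av)-\ell'_{A\cdot a}(v)$ depends only on $A$, $a$ and
$q(v)$. It is non-negative, as we see by choosing $v$ in the given state with
$\ell'_{A\cdot a}(v)=0$. By telescoping, $\ell(w)$ is a sum of non-negative
numbers: one for each position, determined by its letter, the class of the prefix
and the state of the suffix, and two more that are recognizable functions of $w$.
So the function is rational.
\end{proof}

\begin{corollary}\label{cor:light}
Every splittable function has linear growth. Every light splittable function is
regular.
\end{corollary}

\begin{proof}
For the first claim, identify all output letters and apply
Proposition~\ref{prop:unary}. For the second, split the output greedily into a
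bounded number of factors of period $P$. The $i$-th factor (empty if absent) is a
rational function of the output, hence a splittable function of the input. It is
determined by its first $P$ letters and its length. The former are recognizable
by Lemma~\ref{lem:closure}, and the latter, written in unary, is regular by
Proposition~\ref{prop:unary}. So each factor is a regular function of the input,
and so is their concatenation.
\end{proof}

\subsection{Aligning the outputs}\label{sec:align}

For a non-empty finite set $T$ of words, let $H_T(v)$ be the convolution of the
words $f(uv)$, $u\in T$. We want a right congruence of finite index such that
$H_T$ is splittable whenever $T$ lies in one class. Bounded edit distance between
the outputs is not enough for this.

\begin{example}
Consider the regular function with $f(\e)=\e$,
$f(av)=0^{|v|_a}10^{|v|_b}$ and $f(bv)=0^{|v|_b}10^{|v|_a}$. The words $f(av)$
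and $f(bv)$ are at edit distance at most $2$. But $H_{\{a,b\}}$ is not
splittable: its tracks agree exactly when $|v|_a=|v|_b$, and by
Lemma~\ref{lem:closure} this would be a regular property.
\end{example}

A \emph{scheme} for $f$ consists of a right congruence of finite index and, for
each class $A$, a finite partition of $\Sigma^*$ into sets $B$, with a
factorization \eqref{eq:fact} on each $A\times B$. These rectangles are the
\emph{cells} of the scheme. In a cell we put
\[
  \pi_s(u)=|x_0(u)\cdots x_{s-1}(u)|,
\]
so that $y_s(v)$ occurs in $f(uv)$ at offset
$\pi_s(u)+|y_1(v)\cdots y_{s-1}(v)|$.

\begin{definition}
The piece $y_s$ of a cell $A\times B$ is \emph{stable} if, for every two
congruent words $u,u'$, the difference $\pi_s(um)-\pi_s(u'm)$ is bounded as $m$
ranges over the words with $um\in A$. The bound may depend on $u$ and $u'$. A
scheme is stable if all pieces $y_s$ of all its cells are stable.
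\end{definition}

To obtain a stable scheme we recode the output. Identify $\Gamma$ with a cyclic
group. For $Q\ge1$, let $\Delta_Q(z)$ be the word of length $|z|$ whose $i$-th
letter is $z(i)-z(i-Q)$, where $z(j)=0$ for $j\le0$. The map $\Delta_Q$ is a
bijection, and both it and its inverse are rational.

\begin{proposition}\label{prop:stable}
If $f$ is splittable, then $\Delta_Q\circ f$ has a stable scheme for some $Q$.
\end{proposition}

We postpone the proof and first show that stability gives the alignment we want.

\begin{lemma}\label{lem:conv}
Suppose that $f$ has a stable scheme and that $T$ is a non-empty finite subset of
one of its classes. Then $H_T$ is splittable.
\end{lemma}

\begin{proof}
Fix $u_0\in T$ and consider a cut $(m,v)$ of the argument of $H_T$. The pairs
$(um,v)$, $u\in T$, all lie in the same cell. By stability, the numbers
$e_s(u)=\pi_s(um)-\pi_s(u_0m)$ lie in $[-D,D]$ for a constant $D$. Fix the cell,
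these numbers, and the first and last $2D$ letters of every $y_s(v)$ (the whole
word, if it is shorter than $2D$). This divides the pairs $(m,v)$ into finitely
many rectangles.

If $|y_s(v)|\ge2D$, remove from its occurrence in $f(umv)$ the first $D-e_s(u)$
and the last $D+e_s(u)$ positions. The remaining interval is the same for all
$u\in T$, and the factor of $H_T(mv)$ on it depends only on $v$. The factors
outside these intervals are made of the words $x_s(um)$ and of the letters we
fixed, so they depend only on $m$.
\end{proof}

The proof of Proposition~\ref{prop:stable} begins by showing that instability can
be confined to light pieces.

\begin{lemma}\label{lem:scheme}
Every splittable function $f$ has a scheme in which each piece $y_s$ is stable or
light.
\end{lemma}

\begin{proof}
Let $u\sim u'$ if the edit distance between $f(uv)$ and $f(u'v)$ is bounded as
$v$ varies. This is a right congruence. Words of the same colour in a grid for
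$f$ are equivalent, so it has finite index.

Fix a class $A$ and representatives $u_1,\dots,u_n$ of the colours contained in
it. Let $Y_i(v)=\#y_1(v)\#\cdots\#y_k(v)\#$, where $\#$ is a new letter and the
pieces are those of the grid rectangle containing $(u_i,v)$. The word $Y_i(v)$ is
at bounded edit distance from $f(u_iv)$. Hence $Y_1(v),\dots,Y_n(v)$ are at
bounded distance from each other. They therefore have a common subsequence over
$\Gamma$ that omits a bounded number of letters from each of them. Cut this
subsequence wherever some $Y_i(v)$ has an omitted letter. This gives
\[
  Y_i(v)=c_{i,0}\,z_1(v)\,c_{i,1}\cdots z_r(v)\,c_{i,r}\qquad(1\le i\le n),
\]
where $r$ and the lengths of the words $c_{i,j}$ are bounded. Partition the words
$v$ according to their colour, the number $r$, and the words $c_{i,j}$. If $u$
has the colour of $u_i$, then $f(uv)$ is obtained by substituting
$x_0(u),\dots,x_k(u)$ for the letters $\#$, all of which lie in the words
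$c_{i,j}$. So on $A\times B$, for each part $B$, we get a factorization whose
pieces depending on $v$ are $z_1,\dots,z_r$. This defines the scheme.

From now on the notation \eqref{eq:fact} refers to this scheme. Suppose that the
piece $y_s$ of a cell $A\times B$ is not stable, as witnessed by $u\sim u'$. Let
$D$ bound the edit distance between $f(uw)$ and $f(u'w)$ for all $w$. Choose $m$
with $um\in A$ such that $d=\pi_s(u'm)-\pi_s(um)$ satisfies $|d|>D$.

For $v\in B$, the word $f(umv)$ consists of at most $D$ deleted letters and at
most $D+1$ intervals, each of which reappears in $f(u'mv)$ shifted by some $e$
with $|e|\le D$. The intersection of such an interval with the occurrence of
$y_s(v)$ also reappears shifted by $d$. By the overlap property it has period
$|d-e|>0$. Thus $y_s(v)$ is a product of at most $2D+1$ words of period
$(|d|+D)!$, and $y_s$ is light.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
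Take the scheme of Lemma~\ref{lem:scheme}, with its congruence $\sim$. Choose $Q$
such that all unstable pieces have bounded $Q$-weight, and let
$g=\Delta_Q\circ f$.

We first build a scheme for $g$. Subdivide each cell to fix the first and last
$Q$ letters of every $y_s(v)$ (the whole word, if it is shorter). In $g(uv)$, the
factor on the positions of $y_s(v)$ other than the first $Q$ depends only on $v$.
We take it as the new $y_s(v)$. The remaining factors depend only on $u$. Each
formerly unstable piece now has a bounded number of non-zero letters. Subdivide
to fix the sequence of these letters, and regard them as constant pieces
depending on $u$. This replaces each such piece by several pieces with values in
$0^*$, which we call \emph{null}.

As long as some null piece has bounded length on its cell, subdivide that cell
according to the value of the piece and merge it with its two neighbours. This
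terminates, because the new cells have fewer pieces. So every null piece now has
unbounded length on its cell. The other pieces $y_s$ are still stable, since on
each new cell their functions $\pi_s$ have changed only by constants.

Next, for $s=1,\dots,k$ in this order, if $y_s$ is null, move the trailing zeros
of $x_{s-1}(u)$ to the front of $x_s(u)$. This preserves the product and changes
only $\pi_s$. Afterwards, the piece before a null piece is empty or ends with a
non-zero letter.

We now refine the congruence. Let $u\approx u'$ if $u\sim u'$ and there is $D$
such that, for all $w$, each non-zero position of $g(uw)$ is within distance $D$
of a non-zero position of $g(u'w)$, and conversely. This is a right congruence.
It has finite index, because $u\approx u'$ holds whenever $u\sim u'$ and
\[
  x_s(u)\in0^*\iff x_s(u')\in0^*
\]
for all $s$ and all cells over their class. Indeed, in that case a non-zero
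letter in any piece has a non-zero counterpart in the corresponding piece, at a
distance bounded by the total length of the words $x_s(u)$ and $x_s(u')$.
Restrict the cells to the classes of $\approx$.

It remains to show that null pieces have become stable. Fix $u\approx u'$, with
constant $D$, and a cell $A\times B$. We bound $d=\pi_s(um)-\pi_s(u'm)$ by
induction on $s$, starting from $\pi_0=0$. We may assume that $y_s$ is null, and
by symmetry an upper bound suffices.
\begin{itemize}
\item If $x_{s-1}(um)$ is empty, then $d\le\pi_{s-1}(um)-\pi_{s-1}(u'm)$, which
is bounded by induction.
\item Otherwise $d\le D$. Suppose instead that $d>D$. Choose $v\in B$ with
$|y_s(v)|\ge d+D$, and let $p$ be the offset of $y_s(v)$ in $g(umv)$. Position
$p$ of $g(umv)$ is non-zero. In $g(u'mv)$, the piece $y_s(v)$ has offset $p-d$,
so it fills $[p-D,p+D]$ with zeros. This contradicts the choice of $D$.\qedhere
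\end{itemize}
\end{proof}

\subsection{Cores}\label{sec:cores}

We will extend each piece $y_s(v)$ as far as the outputs agree over a whole
class. The next lemma shows that finitely many prefixes determine this extension,
simultaneously for all $v$.

\begin{lemma}\label{lem:test}
Every non-empty set $X\subseteq(\Gamma^*)^{k+1}$ has a non-empty finite subset
$X_0$ such that, for all $y\in(\Gamma^*)^k$,
\[
  \lcp\{x\langle y\rangle:x\in X_0\}=\lcp\{x\langle y\rangle:x\in X\}.
\]
\end{lemma}

\begin{proof}
Otherwise there is a \emph{bad} sequence $x^1,x^2,\dots$, meaning that for every
$n$ there is $y$ such that
$\lcp(x^1\langle y\rangle,\dots,x^n\langle y\rangle)$ is not a prefix of
$x^{n+1}\langle y\rangle$. Infinite subsequences of a bad sequence are bad. So we
may assume that each coordinate is either constant or strictly increasing in
length. They are not all constant. The leading constant coordinates, with the
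words $y_s$ that follow them, form a common prefix and can be deleted. Thus
$|x_0^n|$ is strictly increasing. Passing to a subsequence, we assume that
$x_0^n$ converges to an infinite word $\omega$.

Suppose first that $\omega$ is not ultimately periodic. The offset of $y_s$ in
$x^2\langle y\rangle$ exceeds its offset in $x^1\langle y\rangle$ by a number
$d_s>0$ independent of $y$. Let
$L(y)=\lcp(x^1\langle y\rangle,x^2\langle y\rangle)$. In $x^2\langle y\rangle$,
the part of $y_s$ that lies within $L(y)$ also occurs $d_s$ positions earlier, so
it has period $d_s$. Hence, for $d=d_1\cdots d_k$, the $d$-weight of $L(y)$ is
bounded independently of $y$. Since $\omega$ has infinitely many $d$-breaks, it
has a prefix $p$ that is a prefix of no $L(y)$. Choose $n\ge2$ such that $x_0^n$
and $x_0^{n+1}$ begin with $p$. For every $y$, the word
$\lcp(x^1\langle y\rangle,\dots,x^n\langle y\rangle)$ is then a prefix of $p$,
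and so of $x^{n+1}\langle y\rangle$. This contradicts badness.

Suppose now that $\omega$ is ultimately periodic. After dropping finitely many
terms and deleting a common prefix, $\omega=z^\omega$ and every $x_0^n$ begins
with $z$. Let $d=|z|$. Pass to a subsequence in which every non-constant
coordinate satisfies two conditions:
\begin{itemize}
\item it has length at least $d$, and its first and last $d$ letters are fixed;
\item either it never has a $d$-break, or it always has one and the position of
the first one is non-decreasing in $n$. For coordinate $0$ we require this
position to be strictly increasing, which is possible since $x_0^n$ converges to
$z^\omega$.
\end{itemize}
Fix $y$ and let $\lambda_n=|\lcp(x^n\langle y\rangle,\omega)|$. Then
$\lambda_n+1$ is the least of the following numbers: $|x^n\langle y\rangle|+1$;
the right end of the first break inside each non-constant coordinate that has
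one; and the right ends of the breaks not contained in a non-constant coordinate.
Breaks of the last kind end after $x_0^n$, and by the first condition they end at
the same places within the factors $y_s$ and $x_s^n$ for all $n$. So every number
in the list is strictly increasing in $n$, and $\lambda_1<\lambda_2<\lambda_3$.
Therefore $\lcp(x^1\langle y\rangle,x^2\langle y\rangle)$ is the prefix of
$\omega$ of length $\lambda_1$, which is a prefix of $x^3\langle y\rangle$. As
$y$ was arbitrary, this again contradicts badness.
\end{proof}

For the rest of this subsection, fix a function $f$ with a stable scheme, and let
$k$ bound the number of pieces $y_s$ in a cell. For a cell $A\times B$ and
$v\in B$, write \eqref{eq:fact} as $f(uv)=L_s(u,v)\,y_s(v)\,R_s(u,v)$. Let
$l_s(v)$ be the longest common suffix of the words $L_s(u,v)$, $u\in A$, and let
$r_s(v)$ be the longest common prefix of the words $R_s(u,v)$, $u\in A$. The
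\emph{extension} $E_s(u,v)$ is the interval of $f(uv)$ occupied by the
corresponding occurrence of $l_s(v)y_s(v)r_s(v)$.

By Lemma~\ref{lem:test} and its mirror image, each class $A$ has a finite subset
$T_A$ that yields the same words $l_s(v)$ and $r_s(v)$ as $A$, for all $v$ and
$s$. We fix $T_A$ and a word $u_A\in T_A$. Enlarging $T_A$ if needed, we take
$u_A=\e$ for the class of $\e$.

The definition of cores has some parameters, chosen in the following order:
\begin{itemize}
\item finite sets $U_A$ with $T_A\subseteq U_A\subseteq A$;
\item an integer $N\ge1$ with $|x_0(u)x_1(u)\cdots|\le N$ for all cells
$A\times B$ and all $u\in U_A$;
\item a positive multiple $P$ of $(2N)!$;
\item an integer $K\ge2N+kP$.
\end{itemize}
The two lemmas below hold for every such choice. Breaks and weights now refer
to~$P$.

\begin{definition}
The \emph{core} of an interval $I$ is the set of positions $p\in I$ such that
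both $I\cap[1,p]$ and $I\cap[p,\infty)$ have weight greater than $K$.

Let $T$ be a finite set of words and $u\in T$. An interval $I$ of $f(uv)$ is
\emph{$T$-persistent} if for each $u'\in T$ there is a \emph{shift} $e\in[-N,N]$
with $f(uv)[I]=f(u'v)[I+e]$. We denote by $Z(T,u,v)$ the union of the cores of
all $T$-persistent intervals of $f(uv)$.
\end{definition}

The core of $I$ is an interval, its location in $I$ depends only on the factor on
$I$, and it grows with $I$. It is non-empty if $I$ has weight greater than
$2K+P$, since it then contains the right end of the $(K+1)$-th break. Note also
that $Z(T,u,v)$ can only shrink when $T$ grows.

\begin{lemma}\label{lem:cores}
Let $T_A\subseteq T\subseteq U_A$, $u\in T$ and $v\in\Sigma^*$.
\begin{enumerate}
\item $Z(T,u,v)$ has at most $k$ components, namely the non-empty cores of the
extensions $E_s(u,v)$.
\item The sequence of factors of $f(uv)$ on these components depends only on $A$
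and $v$.
\item Every interval disjoint from $Z(T,u,v)$ has weight at most $K+k(2K+P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E_s$ for $E_s(u,v)$. This interval is $T$-persistent, with shifts
$\pi_s(u')-\pi_s(u)$. We make two observations.
\begin{itemize}
\item[(a)] Two $T$-persistent intervals that share a break have the same shift
for every $u'\in T$. Otherwise, by the overlap property, the factor on that break
has a period $d\le2N$. As $d$ divides $P$, its first and last letters would be
equal.
\item[(b)] A $T$-persistent interval $I$ that shares a break with $E_s$ is
contained in $E_s$. Indeed, by (a), the interval $I\cup E_s$ reappears in all
$f(u'v)$, $u'\in T_A$, with the shifts of $y_s(v)$. By the choice of $T_A$, it
cannot be larger than $E_s$.
\end{itemize}
A break that is not contained in any piece $y_s(v)$ starts in a piece $x_s(u)$ or
in the last $P$ positions of a piece $y_s(v)$. There are at most $N+kP\le K$ such
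breaks. So a $T$-persistent interval with non-empty core has a break inside some
$y_s(v)$, and by (b) it is contained in $E_s$. It follows that $Z(T,u,v)$ is the
union of the cores of the intervals $E_s$.

Suppose that $p$ is in the core of $E_s$, that $q$ is in the core of $E_t$, and
that $0\le q-p\le2N$. Then $E_s\cap[1,p]$ and $E_t\cap[1,p]$ have weight greater
than $K-2N\ge0$. Both end at $p$, so one contains the other and they share a
break. By (b) we get $E_s=E_t$, and by (a) this equality holds with any $u'\in T$
in place of $u$. Hence two non-empty cores either coincide for all $u\in T$, or
are at distance greater than $2N$ for all $u\in T$. This proves the first item.
Changing $u$ moves each core by at most $N$, so it preserves their order. Taking
$T=U_A$ gives the second item.

Finally, let $J$ be an interval disjoint from $Z(T,u,v)$. Its intersection with a
piece $y_s(v)$ lies in $E_s$, so it has empty core and weight at most $2K+P$. At
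most $K$ breaks of $J$ lie in no such piece.
\end{proof}

For $1\le j\le k$, let $g_{A,j}(v)$ be the $j$-th factor in the sequence of
Lemma~\ref{lem:cores}(2), or $\e$ if the sequence is shorter. These words will be
the register contents of a streaming transducer. An \emph{$A$-expression} is a
function of $v$ given by a recognizable case distinction, where each case is a
fixed concatenation of regular functions and functions $g_{A,j}$.

\begin{lemma}\label{lem:express}
Let $u\in U_A$, and let $U$ be finite with $U_A\subseteq U\subseteq A$. Let
$J(v)$ be a set of positions defined by an MSO formula over $H_U(v)$. There is an
$A$-expression whose value is $f(uv)[J(v)]$ whenever $J(v)$ is an interval of
$f(uv)$ that contains every component of $Z(U_A,u,v)$ that it meets.
\end{lemma}

\begin{proof}
The set $Z(U_A,u,v)$ is MSO-definable over $H_U(v)$, because persistence compares
letters at distance at most $N$, and $P$ and $K$ are constants. When $J(v)$ is as
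stated, Lemma~\ref{lem:cores} gives
\[
  f(uv)[J(v)]=h_0(v)\,g_{A,i+1}(v)\,h_1(v)\cdots g_{A,i+r}(v)\,h_r(v),
\]
where $i+1,\dots,i+r$ are the numbers of the components inside $J(v)$, and the
words $h_j(v)$ lie on intervals disjoint from $Z(U_A,u,v)$. Give $i$, $r$ and
$h_0,\dots,h_k$ the default values $0$ and $\e$ where they are undefined. They
are then rational functions of $H_U(v)$. By Lemmas~\ref{lem:conv}
and~\ref{lem:closure}, they are splittable functions of $v$. So $i$ and $r$ are
recognizable. The functions $h_j$ are light by Lemma~\ref{lem:cores}(3), hence
regular by Corollary~\ref{cor:light}.
\end{proof}

\subsection{Regularity of arbitrary splittable functions}\label{sec:general}

It remains to choose the sets $U_A$ so that the cores at successive cuts are
nested.

\begin{mainagain}
A function $f:\Sigma^*\to\Gamma^*$ is regular if and only if it is splittable, or
equivalently, computed by a protocol.
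\end{mainagain}

\begin{proof}
Suppose that a deterministic two-way transducer computes $f$. Its successful runs
have finitely many crossing sequences. The pairs $(u,v)$ with a given crossing
sequence at the cut form a rectangle, and the outputs between successive
crossings give a factorization on it.

Conversely, let $f$ be splittable. Since $\Delta_Q^{-1}$ is rational,
Proposition~\ref{prop:stable} allows us to assume that $f$ has a stable scheme.
Write $A\cdot a$ for the class of $u_Aa$, and put
\[
  U_A=T_A\ \cup\bigcup_{A'\cdot a=A}T_{A'}a .
\]
Choose $N,P,K$ as in Section~\ref{sec:cores}. For every class $A$, letter $a$ and
word $v$, we have $T_Aa\subseteq U_{A\cdot a}$, and therefore
\[
  Z(U_{A\cdot a},\,u_Aa,\,v)\ \subseteq\ Z(T_Aa,\,u_Aa,\,v)\ =\ Z(T_A,\,u_A,\,av).
\]
The equality holds because both sides are defined from the same words $f(uav)$,
$u\in T_A$. Let $J(v)$ be the $j$-th component of the middle set, or the empty
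set if there is none. It is MSO-definable over $H_{U_{A\cdot a}}(v)$, and it
carries the word $g_{A,j}(av)$. By the inclusion, it contains every component of
the left set that it meets. So Lemma~\ref{lem:express} shows that
$v\mapsto g_{A,j}(av)$ is an $(A\cdot a)$-expression. The same lemma, with $u=\e$
and $J(v)$ the set of all positions of $f(v)$, shows that $f$ is an expression
over the class of $\e$.

These finitely many expressions define a streaming transducer that reads its
input from right to left. It runs automata for all the case distinctions, and
streaming transducers for all the regular functions occurring in the expressions.
These exist by Theorem~\ref{thm:sst} and closure under reversal. It has one more
register for each pair $(A,j)$, which holds $g_{A,j}(v)$ after the suffix $v$ has
been read. The expressions give the updates of these registers and the final
output. By Corollary~\ref{cor:light}, $f$ has linear growth.
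Theorem~\ref{thm:sst} and closure under reversal now show that $f$ is regular.
\end{proof}

\section{Splittable functions on trees}\label{sec:trees}

We now consider finite trees over a ranked alphabet whose symbols have arity at
most two. A \emph{context} is a tree with one hole $\hole$. Contexts form a
monoid that acts on trees, and we write $ut$ for the context $u$ with the tree
$t$ in its hole. Definition~\ref{def:split} applies to functions from trees to
words, with $u$ ranging over contexts and $v$ over trees. In this section
\emph{regular} means MSO-definable.

\begin{theorem}\label{thm:trees}
A function from trees to words is MSO-definable if and only if it is splittable.
\end{theorem}

We use two published results. The first concerns \emph{top-down transducers}
(deterministic, tree-to-word, with regular look-ahead). Such a transducer defines
finitely many functions by simultaneous recursion. The value of each on
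$\sigma(t_1,\dots,t_n)$ is a concatenation of letters and of values on the trees
$t_i$, selected by $\sigma$ and by recognizable functions of the $t_i$. The
transducer is \emph{finite-copying} if the evaluation makes a bounded number of
calls on each subtree. Engelfriet and Maneth~\cite{EM99,EM03} proved that the
following are equivalent for a function from trees to words: it is MSO-definable;
it is computed by a finite-copying top-down transducer; it has linear growth and
is computed by a top-down transducer.

The second is Ehrenfeucht's compactness theorem~\cite{AL85,Gub86}: every system
of word equations in finitely many unknowns, with constants from a finite
alphabet, has the same solutions as one of its finite subsystems.

Lemma~\ref{lem:closure} holds for trees with the same proof, using the
Myhill--Nerode theorem for trees. Sections~\ref{sec:align} and~\ref{sec:cores}
use only Lemma~\ref{lem:closure}, Corollary~\ref{cor:light}, and the fact that
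the left arguments form a monoid acting on the right arguments. So they hold for
trees once Corollary~\ref{cor:light} does. What is new is that a binary node has
two independent subtrees.

\begin{lemma}\label{lem:sibling}
Let $f$ be splittable, and consider the congruence on contexts defined in the
proof of Proposition~\ref{prop:unary}, or the congruence $\approx$ defined in the
proof of Proposition~\ref{prop:stable}. For every context $u$ and binary symbol
$\sigma$, the classes of $u\sigma(\hole,t)$ and of $u\sigma(t,\hole)$ are
recognizable functions of $t$.
\end{lemma}

\begin{proof}
Let $t\equiv t'$ if plugging $t$ and $t'$ into the same hole of any tree with two
holes gives congruent contexts. This is a congruence on trees, and it determines
the classes in question. We show that it has finite index. If $t,t'$ have the
same colour in a grid for $f$, then $f(ct)$ and $f(ct')$ are at bounded edit
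distance as $c$ ranges over all contexts. In particular their lengths differ by a
bounded amount. Suppose that $t,t'$ also have the same colour in a grid for
$\Delta_Q\circ f$, and that $y_s(t)\in0^*\iff y_s(t')\in0^*$ for all its pieces.
Then the non-zero positions of the two recoded outputs are within bounded
distance of each other, as in the proof of Proposition~\ref{prop:stable}. These
bounds are uniform in $c$, hence in the tree that fills the other hole. So
$t\equiv t'$.
\end{proof}

Given a class $A$, a binary symbol $\sigma$ and trees $t_1,t_2$, we write $A_1$
for the class of $u_A\sigma(\hole,t_2)$ and $A_2$ for the class of
$u_A\sigma(t_1,\hole)$.

\begin{lemma}\label{lem:treelight}
Proposition~\ref{prop:unary} and Corollary~\ref{cor:light} hold for trees.
\end{lemma}

\begin{proof}
We follow the proof of Proposition~\ref{prop:unary}. At a binary symbol the
defect is
\[
  \ell_A(\sigma(t_1,t_2))-\ell_{A_1}(t_1)-\ell_{A_2}(t_2).
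\]
The pairs $(t_1,t_2)$ are covered by finitely many rectangles on which $A_1,A_2$
are fixed and the first term has the form $p_1(t_1)+p_2(t_2)$. Fixing $t_2$ shows
that $p_1-\ell_{A_1}$ is bounded there, and fixing $t_1$ shows the same for
$p_2-\ell_{A_2}$. So the defect is bounded. By Lemmas~\ref{lem:closure}
and~\ref{lem:sibling}, the states $q(t_1),q(t_2)$ of some deterministic bottom-up
automaton determine $A_1$, $A_2$ and the defect. Define $\ell'_A$ as before. Its
defects again depend only on the states. They are non-negative, as we see by
choosing $t_1,t_2$ in the given states with
$\ell'_{A_1}(t_1)=\ell'_{A_2}(t_2)=0$. Unary symbols are handled as letters were.
This gives a top-down transducer that makes one call on each subtree. The proof
of Corollary~\ref{cor:light} is unchanged.
\end{proof}

Now assume that $f$ has a stable scheme given by Proposition~\ref{prop:stable},
and fix $T_A$ and $u_A$ as in Section~\ref{sec:cores}. For a class $A$ and a
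binary symbol $\sigma$, let
\[
  G(t_1,t_2)=H_{T_A}(\sigma(t_1,t_2)).
\]
A factorization of $G$ alternates between \emph{$t_1$-pieces}, which depend only
on $t_1$, and \emph{$t_2$-pieces}. We allow either kind at its two ends.

\begin{lemma}\label{lem:double}
The pairs $(t_1,t_2)$ can be partitioned into finitely many rectangles
$V\times W$ of regular tree languages, on each of which $A_1,A_2$ are fixed and
$G$ has a factorization with the following properties.
\begin{enumerate}
\item For each fixed $t_2\in W$, the borders of the pieces in $G(t_1,t_2)$, for
$t_1\in V$, are MSO-definable over $H_U(t_1)$ for some finite $U\subseteq A_1$.
The symmetric statement holds for fixed $t_1$.
\item If there is more than one piece, then all pieces have unbounded length.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sibling} we may work in a regular rectangle $V\times W$ on
which $A_1,A_2$ are fixed. By Lemma~\ref{lem:conv}, there are finite colourings
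$\alpha$ of $V$ and $\beta$ of $W$, and tuples $x^a(t_2)$ and $y^b(t_1)$ indexed
by the colours that occur, such that
\[
  G(t_1,t_2)=x^{\alpha(t_1)}(t_2)\big\langle y^{\beta(t_2)}(t_1)\big\rangle .
\]
Call $(a,(y^b)_b)$ a \emph{solution for $t_1$} if
$G(t_1,t_2)=x^a(t_2)\langle y^{\beta(t_2)}\rangle$ for all $t_2\in W$. For each
pair of colours $a,a'$, apply the compactness theorem to the system
\[
  x^a(t_2)\big\langle Y^{\beta(t_2)}\big\rangle
  =x^{a'}(t_2)\big\langle\bar Y^{\beta(t_2)}\big\rangle\qquad(t_2\in W)
\]
in tuples of unknowns $Y^b,\bar Y^b$. We obtain a finite set $W_0\subseteq W$
that suffices for all these systems, and we let it meet every colour. Every $t_1$
has a solution, which we can substitute for $a'$ and $\bar Y$. Hence a candidate
is a solution for $t_1$ as soon as it satisfies the equations for $t_2\in W_0$.

Let $U=\{u\sigma(\hole,t_2):u\in T_A,\ t_2\in W_0\}\subseteq A_1$. The words
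$G(t_1,t_2)$, $t_2\in W_0$, are written on the tracks of $H_U(t_1)$. A solution
is specified by $a$ and by a bounded number of cut points in these words. Its
correctness is an MSO property, since the words $x_s^a(t_2)$ are constants and
the copies of each $y_s^b$ lie at constant shifts from each other. Replace
$\alpha(t_1)$ and $y^b(t_1)$ by the solution with the lexicographically least
specification. The new cut points are MSO-definable over $H_U(t_1)$, and the new
colouring is recognizable by Lemmas~\ref{lem:conv} and~\ref{lem:closure}.

Keeping the new $\alpha$ and $y^b$ fixed, do the same for $\beta$ and $x^a$. The
rectangles given by the two colourings are now regular. Within one of them, when
one argument is fixed, the borders of the pieces differ from the selected cut
points by constants. This gives the first property.

If a piece has bounded length, its value is recognizable by the first property.
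Subdivide according to this value and merge the piece with its neighbours. This
preserves the first property and decreases the number of pieces, unless there is
only one. Repeating this step gives the second property.
\end{proof}

The key point in the proof of the theorem is that such a factorization cannot cut
through a core of either subtree.

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
Suppose that a finite-copying top-down transducer computes $f$. Fix the
look-ahead information about $t$ and the sequence of calls made on $t$ in the
evaluation of $f(ut)$. This gives finitely many rectangles, each with a
factorization.

Conversely, let $f$ be splittable. After recoding, it has a stable scheme. For
all $A$ and binary $\sigma$, take the rectangles of Lemma~\ref{lem:double} and a
base point $(t_1^0,t_2^0)$ in each. Define the sets $U_A$ as in
Section~\ref{sec:general}, using the unary symbols. In addition, put
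$u^1=u_A\sigma(\hole,t_2^0)$ into $U_{A_1}$ and $u^2=u_A\sigma(t_1^0,\hole)$ into
$U_{A_2}$. By stability, we can choose $N$ so that it also bounds
$|\pi_s(um)-\pi_s(u_Am)|$ for all classes $A$, all $u\in T_A$, all contexts $m$
and all relevant cells. We will impose finitely many further conditions on $P$
and then on $K$.

\smallskip\noindent\emph{Locating the cores.}
Fix one rectangle $V\times W$, a cell $A_2\times B$ and an index $s$. For
$t_1\in V$ and $t_2\in W\cap B$, consider the extension
\[
  E(t_1,t_2)=E_s\big(u_A\sigma(t_1,\hole),\,t_2\big)
\]
on the $u_A$-track of $G(t_1,t_2)$. It carries a word $z$ that depends only on
$t_2$. By the choice of $N$ it is $T_A$-persistent, so
\begin{equation}\label{eq:inside}
  \text{the core of }E(t_1,t_2)\text{ is contained in }
  Z\big(T_A,u_A,\sigma(t_1,t_2)\big).
\end{equation}

For a $t_2$-piece $x$ of $G$, the offset of $E(t_1,t_2)$ relative to $x$ has the
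form $\theta_x(t_1)+\eta_x(t_2)$. Call $x$ \emph{locked} if $\theta_x$ is
constant on $V$. Two different $t_2$-pieces are separated by a $t_1$-piece of
unbounded length, so at most one is locked.

If $x$ is not locked, choose $t_1'\in V$ with
$d=\theta_x(t_1')-\theta_x(t_1^0)\ne0$. We claim that the overlap of
$E(t_1^0,t_2)$ with $x$ has period $|d|$. Suppose that positions $i$ and $i+d$ of
$z$ both lie in this overlap. The letter of $x$ that is aligned with $z(i+d)$ for
$t_1^0$ is aligned with $z(i)$ for $t_1'$. So $z(i)=z(i+d)$, as claimed. We
require $P$ to be a multiple of all these finitely many numbers $d$.

It follows that every break of $E(t_1^0,t_2)$ either lies in the locked piece or
is contained in no $t_2$-piece. There are at most $c+nP$ breaks of the second
kind, where $c$ is the total length of the $t_1$-pieces at $t_1^0$, and $n$ is
the number of pieces. We require $K\ge c+nP$. Each position of the core then has
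a break of the locked piece on both sides, so the core lies inside that piece.
Since the piece is locked, the core occupies the same positions of it for all
$t_1\in V$.

Together with Lemma~\ref{lem:cores}(1) and \eqref{eq:inside}, this proves the
following statement for all $(t_1,t_2)\in V\times W$.
\begin{itemize}
\item[$(*)$] Every component of $Z(U_{A_2},u^2,t_2)$ lies inside a $t_2$-piece of
$G(t_1^0,t_2)$, and the corresponding positions of that piece in $G(t_1,t_2)$
belong to $Z(T_A,u_A,\sigma(t_1,t_2))$.
\end{itemize}
We impose the symmetric conditions on $P$ and $K$ too, so that $(*)$ also holds
with the two subtrees exchanged.

\smallskip\noindent\emph{The recursion.}
The $j$-th component of $Z(T_A,u_A,\sigma(t_1,t_2))$ is MSO-definable over
$G(t_1,t_2)$. By compositionality of MSO, its intersection with a piece is
defined by a formula over that piece, and this formula depends only on the MSO
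types, of some fixed rank, of the other pieces. These types are recognizable by
Lemma~\ref{lem:double}(1) and Lemmas~\ref{lem:conv} and~\ref{lem:closure}. We fix
them by subdividing $V\times W$ into regular rectangles.

Consider the intersection with a $t_2$-piece, and let $J(t_2)$ be the
corresponding interval of the same piece in $G(t_1^0,t_2)$. It is an interval of
$f(u^2t_2)$. By Lemma~\ref{lem:double}(1), it is MSO-definable over $H_U(t_2)$
for some finite $U$ with $U_{A_2}\subseteq U\subseteq A_2$. By $(*)$, it contains
every component of $Z(U_{A_2},u^2,t_2)$ that it meets. Lemma~\ref{lem:express}
shows that the word it carries is given by an $A_2$-expression in $t_2$. The
$t_1$-pieces are symmetric.

Thus, after a recognizable case distinction, $g_{A,j}(\sigma(t_1,t_2))$ is a
concatenation of $A_1$-expressions in $t_1$ and $A_2$-expressions in $t_2$. Unary
symbols and the function $f$ itself are treated as in Section~\ref{sec:general},
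and the values at leaves are constants. Adding top-down transducers for the
regular functions in these expressions gives a top-down transducer for $f$. By
Lemma~\ref{lem:treelight}, $f$ has linear growth, so it is MSO-definable.
\end{proof}

\section{Conclusions}

We proved that a word function is regular exactly when, at every cut of the
input, its output can be assembled from a bounded number of one-sided pieces
after a bounded exchange of information. Origins therefore need not be supplied
in order to characterize regular functions: their existence follows from a
condition on single cuts. The same condition characterizes MSO-definability for
functions from binary trees to words.

The proof is not quantitative. The sets $T_A$ come from a compactness argument,
and we obtain no bound on the resulting transducer in terms of the numbers of
pieces and colours. It would be interesting to relate the least number of pieces
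to the least number of registers of a streaming transducer. The cores also depend
on several choices, so the existence of a canonical transducer for a regular
function remains open.

Another question is whether the characterization extends to tree outputs, with
contexts as pieces. Our arguments about shifts and periods use the linear order
of the output throughout.

\begin{thebibliography}{BGMP18}

\bibitem[AC10]{AC10}
R.~Alur and P.~\v{C}ern\'y.
Expressiveness of streaming string transducers.
In \emph{FSTTCS}, 2010.

\bibitem[AL85]{AL85}
M.~H. Albert and J.~Lawrence.
A proof of Ehrenfeucht's conjecture.
\emph{Theoretical Computer Science}, 41, 1985.

\bibitem[BGMP18]{BGMP18}
F.~Baschenis, O.~Gauwin, A.~Muscholl, and G.~Puppis.
One-way definability of two-way word transducers.
\emph{Logical Methods in Computer Science}, 14(4), 2018.

\bibitem[BLSY26]{BLSY26}
M.~Boja\'nczyk, A.~Lopez, R.~Stefa\'nski, and O.~Yaghoubi.
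Regularity as seen by Alice and Bob.
arXiv:2607.13782, 2026.

\bibitem[BMPP18]{BMPP18}
S.~Bose, A.~Muscholl, V.~Penelle, and G.~Puppis.
Origin-equivalence of two-way word transducers is in PSPACE.
In \emph{FSTTCS}, 2018.

\bibitem[BN23]{BN23}
M.~Boja\'nczyk and L.~T.~D. Nguy\~{\^e}n.
Algebraic recognition of regular functions.
In \emph{ICALP}, 2023.

\bibitem[Boj14]{Boj14}
M.~Boja\'nczyk.
Transducers with origin information.
In \emph{ICALP}, 2014.

\bibitem[Cho77]{Cho77}
C.~Choffrut.
Une caract\'erisation des fonctions s\'equentielles et des fonctions
sous-s\'equentielles en tant que relations rationnelles.
\emph{Theoretical Computer Science}, 5(3), 1977.

\bibitem[DFG20]{DFG20}
G.~Dou\'eneau-Tabot, E.~Filiot, and P.~Gastin.
Register transducers are marble transducers.
In \emph{MFCS}, 2020. arXiv:2005.01342.

\bibitem[EH01]{EH01}
J.~Engelfriet and H.~J. Hoogeboom.
MSO definable string transductions and two-way finite-state transducers.
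\emph{ACM Transactions on Computational Logic}, 2(2), 2001.

\bibitem[EM99]{EM99}
J.~Engelfriet and S.~Maneth.
Macro tree transducers, attribute grammars, and MSO definable tree translations.
\emph{Information and Computation}, 154(1), 1999.

\bibitem[EM03]{EM03}
J.~Engelfriet and S.~Maneth.
Macro tree translations of linear size increase are MSO definable.
\emph{SIAM Journal on Computing}, 32(4), 2003.

\bibitem[FJLW23]{FJLW23}
E.~Filiot, I.~Jecker, C.~L\"oding, and S.~Winter.
A regular and complete notion of delay for streaming string transducers.
In \emph{STACS}, 2023.

\bibitem[FR17]{FR17}
E.~Filiot and P.-A. Reynier.
Copyful streaming string transducers.
In \emph{Reachability Problems}, 2017.

\bibitem[Gub86]{Gub86}
V.~S. Guba.
Equivalence of infinite systems of equations in free groups and semigroups to
finite subsystems.
\emph{Matematicheskie Zametki}, 40(3), 1986.

\bibitem[LPS18]{LPS18}
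M.~Luttenberger, R.~Palenta, and H.~Seidl.
Computing the longest common prefix of a context-free language in polynomial
time.
In \emph{STACS}, 2018.

\bibitem[RS91]{RS91}
C.~Reutenauer and M.-P. Sch\"utzenberger.
Minimization of rational word functions.
\emph{SIAM Journal on Computing}, 20(4), 1991.

\end{thebibliography}

\end{document}
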